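\documentclass[11pt]{article}
\usepackage[plain]{fullpage}
\usepackage{amsthm,amsmath,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sz}[1]{\lVert #1\rVert}
\DeclareMathOperator{\exc}{exc}
\let\leq\leqslant
\let\geq\geqslant

\begin{document}
\title{Reed's conjecture for graphs with linear clique number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brooks' theorem describes the graphs for which one colour can be saved on the greedy bound $\Delta+1$. Reed conjectured in 1998 that half of the gap between this bound and the clique number can always be saved, that is, $\chi\leq\lceil(\Delta+1+\omega)/2\rceil$. For large $\Delta$, this is known when $\omega$ is at most a small power of $\Delta$, and when $\omega/\Delta$ is extremely close to $1$.

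We prove the conjecture, with no error term, for all graphs with $\omega\geq\eps\Delta$ and $\Delta$ sufficiently large in terms of $\eps>0$. The proof uses linear programming duality to attach prices to the vertices of a counterexample, and then determines the local structure of a graph carrying such prices.
\end{abstract}

\section{Introduction}

The chromatic number $\chi$ of a graph lies between its clique number $\omega$ and its maximum degree $\Delta$ plus one. Brooks~\cite{brooks} proved that complete graphs and odd cycles are the only connected graphs reaching the upper bound. His theorem has been carried over to lists, to degenerate partitions and to digraphs, and Gon\c{c}alves, Picasarri-Arrieta, and Reinald~\cite{gpr} unified these versions. In all of them the supply of colours matches the degree. The central question beyond them is how many more colours can be saved when all cliques are much smaller than $\Delta+1$.

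\begin{conjecture}[Reed~\cite{reed}]\label{conj}
Every graph satisfies $\chi\leq\lceil(\Delta+1+\omega)/2\rceil$.
\end{conjecture}

The bound is attained when each vertex of a $5$-cycle is replaced by a clique of size $t$, in which case $\omega=2t$, $\Delta=3t-1$ and $\chi=\lceil 5t/2\rceil$.

\subsection*{Earlier bounds}

Reed settled his conjecture for graphs with nearly the largest possible cliques.

\begin{theorem}[Reed~\cite{reed}]\label{thm:reed}
There is $\eps_0>0$ such that Conjecture~\ref{conj} holds when $\Delta$ is sufficiently large and $\omega\geq(1-\eps_0)\Delta$.
\end{theorem}

At the other end, Bonamy, Kelly, Nelson, and Postle~\cite{bknp} obtained it for large $\Delta$ when $\omega$ is at most a small power of $\Delta$. It also holds for claw-free graphs~\cite{kingreed}. Its fractional version is a theorem of Reed~\cite{mr}, which strengthens a bound of Fajtlowicz~\cite{faj} on the independence number.

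In general, progress has been measured by the largest $a$ for which $\chi\leq\lceil(1-a)(\Delta+1)+a\omega\rceil$ is known, the conjecture being $a=1/2$. For large $\Delta$, this constant was raised to $1/26$ in~\cite{bpp} and to $0.119$ in~\cite{hjk}. Murff and Arsiwalla~\cite{ma} recently obtained $1/4$ for all graphs. The first step past Brooks' theorem, the Borodin--Kostochka conjecture, was recently proved by Wang~\cite{wang}. Kawarabayashi and Picasarri-Arrieta~\cite{kpa} proposed a version of Conjecture~\ref{conj} for digraphs, which contains it as the bidirected case.

\subsection*{Our contribution}

We prove the exact conjecture for every positive ratio $\omega/\Delta$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $\Delta_0$ such that every graph with $\Delta\geq\Delta_0$ and $\omega\geq\eps\Delta$ satisfies $\chi\leq\lceil(\Delta+1+\omega)/2\rceil$.
\end{theorem}

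The number of vertices is unrestricted, and the range includes the tight examples above. By adding a disjoint clique, it follows that all graphs satisfy $\chi\leq(\Delta+\omega)/2+o(\Delta)$. We do not obtain the exact bound when $\omega=o(\Delta)$, and our proof gives no explicit $\Delta_0$.

The starting point is a count going back to~\cite{faj,mr}. With about $(\Delta+\omega)/2$ colours, a vertex that sees every colour sees about $\omega$ of them exactly once. An uncoloured vertex can take such a colour from the neighbour holding it. If two non-adjacent uncoloured vertices can take it from the same neighbour, the colouring improves. Passing an uncoloured vertex around is an idea of Mozhan~\cite{mozhan}, also used in~\cite{ma,wang}, and colouring dense sets last comes from~\cite{reed}.

In Section~\ref{sec:prelim} we set aside the near-components on which the bound may be tight, called \emph{pieces}. In Section~\ref{sec:prices} we show that if the rest cannot be coloured, then its vertices have prices for which no bounded recolouring makes a profit. In Section~\ref{sec:limit} we show that such prices force one more piece.

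\section{Preliminaries}\label{sec:prelim}

We may assume that $\eps\leq\min(\eps_0,1/100)$. By Theorem~\ref{thm:reed}, we consider a graph $G$ with $\eps\Delta\leq\omega\leq(1-\eps)\Delta$ and $\Delta$ large. We set
\[
k=\lceil(\Delta+1+\omega)/2\rceil,\qquad \tau=10^{-8}\eps^3,\qquad \eta=10^{-3}\tau^2,
\]
and fix $0<\gamma\leq\eta$. The last $\gamma\Delta$ colours of $[k]$ are \emph{late} and the others are \emph{early}. Implicit constants may depend on $\eps$, and we omit irrelevant roundings.

Besides the Chernoff bounds and the symmetric local lemma (see~\cite{mr}), we use three tools.
\begin{itemize}
\item[(L1)] Let each bad event $A$ depend on $|A|$ out of a family of independent variables, and let $0<\theta\leq1$. If for each variable the sum of $(1+\theta)^{|A|}\Pr(A)$ over the events depending on it is at most $\theta/2$, then all bad events can be avoided. This is the general local lemma with weights $(1+\theta)^{|A|}\Pr(A)$.
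\item[(L2)] Let each bad event prescribe some values of independent random bijections. If for each event, those sharing an argument or a value of a bijection with it have total probability at most $1/4$, then all can be avoided~\cite{es,hs}.
\item[(L3)] Let each event $A_i$ state that some set of independent trials all succeed, and give it a weight $w_i\in[0,1]$. Let $X$ be the largest weight of a family of occurring events with disjoint sets of trials. Then $\mathbb E\, e^X\leq\exp(2\sum w_i\Pr(A_i))$. As in~\cite{et}, this follows by bounding $e^X$ by the sum of $\prod(e^{w_i}-1)\mathbf 1_{A_i}$ over all disjoint families.
\end{itemize}

\subsection{Pieces}

A \emph{piece} is a set $P$ such that $G[P]$ has minimum degree at least $(1-\eta)\Delta$ and one of the following holds.
\begin{enumerate}[label=(\Roman*)]
\item Some clique $X\subseteq P$ of size at least $\omega-\eta\Delta$ is complete to $P\setminus X$.
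\item $|P|\leq\Delta+\omega+\eta\Delta$, and the non-neighbours in $P$ of each vertex of $P$ contain a clique of size at least $\omega-\eta\Delta$.
\end{enumerate}
We fix a maximal family of disjoint pieces. For each member $P$, let $P^+$ be obtained by adding all vertices with at least $(1-\eps/10)\Delta$ neighbours in $P$. At most $3\eta\Delta$ vertices are added, at most $3\eta\Delta^2$ edges leave $P^+$, and the sets $P^+$ are disjoint.

\begin{lemma}\label{lem:triangles}
Let $F$ be a graph on $n\geq12m$ vertices with independence number at most $\omega$ and all degrees between $\omega+m$ and $(n-3m)/2$. Then $F$ has $m$ disjoint triangles.
\end{lemma}
\begin{proof}
Suppose that a largest packing has $j<m$ triangles, and let $Q$ be the set of uncovered vertices. A vertex of a packed triangle is \emph{loose} if the other two have at least four common neighbours in $Q$. For $v\in Q$, keep its neighbours in $Q$ and, where possible, one loose neighbour in each triangle. The kept vertices are independent. Indeed, an edge among them forms a new triangle with $v$, and its loose ends can be replaced in their triangles. So at least $m$ neighbours of $v$ are not kept.

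We sum this over $v\in Q$. A triangle with no loose vertex contributes at most $|Q|+9$. A triangle with a loose vertex contributes at most the sum of the other two degrees, hence at most $|Q|$. Thus $m|Q|\leq j(|Q|+9)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:seats}
Each piece $P$ has a family of independent subsets of size one or two, called \emph{seats}, such that:
\begin{enumerate}[label=(\alph*),noitemsep]
\item any at most $\tau\Delta$ disjoint seats are classes of a $k$-colouring of $G[P^+]$ whose classes have size at most three;
\item every set of at most $(1-\eps/20)\Delta$ vertices misses $\eps\Delta/400$ disjoint seats;
\item there are $k-\eps\Delta/4$ disjoint seats.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Type (I).} Take a minimum vertex cover $W_1\cup X_1$ of the non-edges between $P^+\setminus P$ and $X$, with $X_1\subseteq X$. By K\H{o}nig's theorem, $W_1$ is matched by non-edges into $X_0=X\setminus X_1$. The set $Q=P^+\setminus(X_0\cup W_1)$ is complete to $X_0$. Hence $|Q|\leq\Delta+1-|X_0|$, and cliques of $Q$ have size at most $\omega-|X_0|$. The seats are the unmatched vertices of $X_0$ and the non-edges of $P\setminus X$. Extending the given non-edges to a maximal matching of non-edges of $Q$ yields at most $|X_0|+(|Q|+\omega-|X_0|)/2\leq k$ classes. This proves (a). Any subset of $P$ is covered by disjoint seats up to $7\eta\Delta$ vertices, which gives (b) and (c).

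\emph{Type (II).} Here $|P|\geq\Delta+\omega-2\eta\Delta$. Let $F$ be the complement of $G[P^+]$. If $m=|P^+|-2k$ is positive, then $m\leq4\eta\Delta$ and the degrees of $F$ lie between $\omega+m$ and $\omega+\eps\Delta/5$. In this case we fix $m$ disjoint triangles by Lemma~\ref{lem:triangles}. The seats are the edges of $F[P]$ avoiding the fixed triangles. A maximal matching in any vertex set misses at most $\omega$ vertices, which gives (b).

For (a) and (c), delete the triangles and the given seats. It suffices to match all but at most one of the remaining vertices. If this fails, the Tutte--Berge formula gives a set $S$ whose removal leaves at least $|S|+2$ components, so $|S|<\omega$. Vertices of $P$ have degree at most $\omega+5\eta\Delta$ in $F$, and at least $(1-10\tau)\Delta$ of them remain outside $S$. One of these has at most $(1-\eps/2)|S|+10\tau\Delta$ neighbours in $S$. Its neighbourhood in $F$ contains an independent set of size $\omega-\eta\Delta$. Adding one vertex from each other component to what remains of this set gives
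\[
\omega\geq\omega-20\tau\Delta-(1-\eps/2)|S|+|S|.
\]
So $|S|\leq40\tau\Delta/\eps$. By the degree bounds, every component now meets $P$, and so has an independent set larger than $\omega/2$. There are two components, a contradiction.
\end{proof}

\subsection{Pieces can be coloured last}

Let $V'$ be the set of vertices outside all sets $P^+$. For $v\in V'$, let $\ell_P(v)=|N(v)\cap P^+|$ and $\ell(v)=\sum_P\ell_P(v)$. Let $V$ consist of the $v\in V'$ with $\ell(v)\leq\Delta-k+\eps\Delta/4$. Then $V$ contains no piece. All partial colourings are proper and use colours from $[k]$.

\begin{lemma}\label{lem:adm}
There is a non-empty family of partial colourings of $G[V]$, called \emph{admissible}, in which every total colouring extends to a $k$-colouring of $G$. For each admissible $\ph$, some colours can be declared \emph{forbidden} at each vertex, the others being \emph{allowed}, so that the following hold.
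\begin{enumerate}[label=(\alph*)]
\item At most $\eps\ell(v)/10+2\Delta^{2/3}$ colours are forbidden at $v$. For $\Delta^{2/3}\leq j\leq\gamma\Delta$, at least $\tau j$ of the last $j$ colours are allowed.
\item Let $\psi$ be a partial colouring in which every newly assigned colour is allowed. Say that $(P,c)$ is \emph{overloaded} if the vertices newly coloured $c$, apart from the two with largest $\ell_P$, send more than $\tau\Delta$ edges to $P^+$. If no pair is overloaded, then $\psi$ is admissible. In general, it becomes admissible after uncolouring $O(N/\Delta)$ vertices, where $N$ counts, over all overloaded $(P,c)$, the edges between $P^+$ and vertices newly coloured $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show the following.
\begin{quote}
$(\ast)$ If some pieces each have $\tau\Delta$ disjoint candidate seats, then one candidate can be chosen in each, so that no edge joins two chosen seats and each $P^+$ receives at most $\tau\Delta$ edges from the chosen seats of other pieces.
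\end{quote}
Choose uniformly at random. For $i\geq0$, consider the candidates sending more than $2^{-i}\eta\Delta$ and at most $2^{1-i}\eta\Delta$ edges to $P^+$, and let $\mu_{P,i}$ be the expected number chosen. Forbid every set of $\lceil20\mu_{P,i}\rceil+i+10$ of them, and every adjacent pair of seats. A seat lies in at most $2^{i+1}$ families of index $i$. So (L1) applies with $\theta=1$, the relevant sum being at most $8\eta/\tau+\sum_i2^{i+2}(e/10)^{i+9}$. Each $P^+$ then receives at most $120\eta\Delta/\tau+50\eta\Delta\leq\tau\Delta$ edges. This proves $(\ast)$.

In each piece, give each late colour a random seat from the family of Lemma~\ref{lem:seats}(c). Since $\ell(v)\leq k-3\eps\Delta/4$ for $v\in V$, the expected number of seats of one colour adjacent to $v$ is at most $1-\eps/2$. We apply (L1) with $\theta=\eps/8$, forbidding:
\begin{itemize}[noitemsep]
\item two colours on one seat, or two adjacent seats with one colour;
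\item seats adjacent to some $v\in V$ for $(1-\tau)j$ of the last $j\geq\Delta^{2/3}$ colours;
\item $\eps\ell(v)/20+\Delta^{2/3}$ seats adjacent to some $v\in V'$.
\end{itemize}
The first kind contributes $O(\eta)$ to each sum, with an absolute constant, and the others contribute $e^{-\Omega(\Delta^{2/3})}$. These seats are now fixed.

Next, \emph{reserve} each vertex of each piece with probability $\eps/100$. By Lemma~\ref{lem:seats}(b) and the local lemma, we may assume two things. Each $v\in V'$ has at most $\eps\ell(v)/100+\Delta^{2/3}$ reserved neighbours. In each piece, $10\tau\Delta$ disjoint reserved seats avoid the neighbours of any given vertex of $V'$, or of any two given vertices of $V$.

A \emph{seating} for a partial colouring of $V'$ also gives reserved seats to some early colours in each piece. All its seats are disjoint, and no seat of colour $c$ is adjacent to a vertex or another seat of colour $c$. The \emph{load} of $c$ on $P$ is the number of edges entering $P^+$ from vertices and seats of colour $c$. We require load at most $\tau\Delta$ whenever $c$ has no seat in $P$. A colouring is admissible if it has a seating. We fix a minimal one, so that at most $3\eta\Delta/\tau$ early colours are seated in each piece. The forbidden colours at $v$ are those of adjacent seats. This gives (a).

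For (b), treat the colours one at a time. Each piece in which $c$ now needs a seat has $\tau\Delta$ available candidates, since the two exceptional vertices leave $10\tau\Delta$ seats and the other constraints remove at most $4\tau\Delta$. Apply $(\ast)$ to these pieces. Other pieces may then need a seat, but their load is at most $2\tau\Delta$, so we repeat until none does. For an overloaded pair, we ignore the new vertices, use the $\tau\Delta$ candidates with fewest new neighbours of colour $c$, and uncolour those neighbours of the chosen seat.

Finally, let an admissible colouring be total on $V$. A vertex of $V'\setminus V$ has at most $k-\eps\Delta/4$ neighbours in $V'$. So these vertices can be given allowed colours one at a time, updating the seating as above. Extend the seats of each piece by Lemma~\ref{lem:seats}(a), allowing empty classes, and match the other classes with the unseated colours at random. A bad event gives a class the colour of an adjacent vertex or seat, or gives one specified colour to two adjacent classes. The events involving one class have total probability at most $\eps$, and those involving one colour in one piece at most $3\tau$. We conclude by (L2).
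\end{proof}

\section{From a counterexample to prices}\label{sec:prices}

From now on, we assume that no admissible colouring is total. An uncoloured vertex of $V$ is a \emph{hole}. We give an early colour $c$ the cost $\kappa_c=0$, a late colour the cost $\kappa_c=1-(k+1-c)/\Delta$, and a hole the cost $1$. The cost of a colouring is the sum over its vertices.

\subsection{Guards and forks}

Fix an admissible $\ph$. The \emph{tokens} of $x$ in colour $c$ are its neighbours of colour $c$. Let $c\neq\ph(x)$ be allowed at $x$. If $x$ has no token in $c$, then $c$ is \emph{free} at $x$. If it has a unique token $t$, then $t$ \emph{guards} $x$ and we draw an \emph{arc} $t\to x$. Let $K_t$ be the set guarded by $t$. Suppose that $x$ has $n_0$ free colours, $n_1$ guards, and $n_2$ other allowed colours different from its own. Put $\exc(x)=\Delta-n_1-2n_2$, which is at least $\ell(x)$. Lemma~\ref{lem:adm}(a) gives
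\begin{equation}\label{eq:guards}
n_1\geq\omega+\exc(x)/2-2n_0-5\Delta^{2/3}.
\end{equation}

A \emph{fork} of length $j$ consists of a vertex $t$ and non-edges $\pi_1,\dots,\pi_j$, where $\pi_1\subseteq K_t$ and each vertex of $\pi_{i+1}$ has a guard in $\pi_i$. The pairs $\pi_1,\dots,\pi_{j-1}$ are monochromatic, and no other two vertices of the fork share a colour. The last pair may contain holes. To \emph{execute} the fork, uncolour $t$ and give each pair the colour of its predecessor. The class of $t$ grows by one, and only the classes meeting $\pi_j$ shrink. A path is \emph{rainbow} if no colour repeats on it.

\begin{lemma}\label{lem:fork}
Consider a set of arcs containing no fork of length at most $j$. Let $Z$ be the set of ends of its rainbow paths $t\to x_1\to\dots\to x_j$, where $t$ and the colours of $x_1,\dots,x_{j-1}$ are given. Then each path is determined by its end, and every non-edge of $Z$ is monochromatic. In particular $Z$ has at most $\omega$ colour classes, counting each hole as one class.
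\end{lemma}
\begin{proof}
A vertex has at most one guard of each colour. If a non-edge of $Z$ is not monochromatic, following its two paths backwards until they meet gives a fork.
\end{proof}

\subsection{Spreading the holes}

Two vertices are \emph{$M$-linked} if they are adjacent or both satisfy $\ell_P\geq\Delta/M$ for some $P$. A vertex is $M$-linked to at most $2M^2\Delta$ others.

\begin{lemma}\label{lem:thin}
In some admissible colouring of minimum cost, every vertex of $G$ is adjacent to at most $\Delta/\log^{150}\Delta$ holes.
\end{lemma}
\begin{proof}
Among the colourings of minimum cost, minimise the largest number $h$ of holes in a neighbourhood. Suppose that $h>\Delta/\log^{150}\Delta$, and let $R=\log^{200}\Delta$. Here linked means $R^2$-linked. Let $F_0$ be the set of holes, and obtain $F_{i+1}$ from $F_i$ by adding every $t$ with $|K_t\cap F_i|\geq\Delta/R^2$.

From $x\in F_R$, follow random arcs down the levels to a hole. Shifting colours along this path refills the class of $x$ and colours the hole. Each step has at least $\Delta/R^2$ choices. So it meets a given vertex with probability at most $R^2/\Delta$. Any step but the first gives a specified colour to a vertex linked to a given one with probability at most $2R^8/\Delta$, because that vertex and the colour determine two random choices. Hence, given a fork whose last pair is in $F_R$, some two such paths can be executed together with it, without overload. This lowers the cost, so no such fork exists. For the same reason, no vertex of $F_R$ has a free colour.

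From each hole, start a walk that moves to a random guard of a colour not yet used. Stop at a uniform time in $[R]$, or earlier if step $i$ leaves $F_i$. By~\eqref{eq:guards}, each step has at least $d=\omega-6\Delta^{2/3}$ choices. By Lemma~\ref{lem:fork}, the walks reaching a vertex $t$ are encoded by leaves of a tree in which each node has at most $\omega$ children. The sum of $\omega^{-\text{length}}$ over them is thus at most $1$. So the expected number of visits to $t$ is at most $(\omega/d)^R\leq2$. The expected number of walks ending at $t$ is at most $2/R+2\Delta/(Rd)=O(1/R)$.

Select each possible walk independently, with $\xi=R^{-10}$ times its probability. Two selected walks \emph{clash} if they meet or give one colour to linked vertices. Shift colours along all walks that are in no clash. This preserves the class sizes. A given walk has $O(R^{-5})$ clashes in expectation. By Chernoff's bound and (L3), each of the following fails near a given vertex with probability $e^{-\Omega(R^2)}$:
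\begin{itemize}[noitemsep]
\item each selected walk has $O(R^3)$ clashes, and no pair $(P,c)$ is overloaded;
\item $O(\xi h/R^2)$ clashing walks start in $N(v)$, and $O(\xi\Delta/R)$ walks end there;
\item if $N(v)$ has at least $h/2$ holes, then at least $\xi h/3$ selected walks start there.
\end{itemize}
The dependency degree is $\Delta^{O(R)}$. The local lemma yields a colouring of the same cost with smaller $h$, a contradiction.
\end{proof}

We fix $\ph$ as in Lemma~\ref{lem:thin}.

\subsection{Rounding fractional recolourings}

Let $D\leq\log^{10}\Delta$ tend to infinity with $\Delta$, and let $L=\log D$ and $\beta=D^{-10}$.

A \emph{move} changes some coloured vertices so as to give a partial colouring. Each changed vertex is \emph{recoloured} with an allowed colour, or \emph{evicted}, that is, uncoloured. We require that there is no overload, even with $\tau/2$ in place of $\tau$. The \emph{size} of the move is the larger of the number of changed vertices and their largest distance. The move \emph{involves} their old and new colours.

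A move may also \emph{sell} a changed vertex $t$, provided that the class of $\ph(t)$ changes only at $t$. That colour is then free on $K_t$. A sale specifies a set $A\subseteq K_t$ with $|A|\leq\Delta/L$ and \emph{supplies} $L/\Delta$ to each member. If $A$ is independent, the sale may be \emph{doubled}, and then it supplies twice as much.

Consider rates $r_m\geq0$ on the moves of size at most $L$, such that for all $v$ and $c$
\begin{equation}\label{eq:rates}
\sum_{m\text{ changes }v}r_m\leq\beta\qquad\text{and}\qquad\sum_{m\text{ gives }c\text{ to }v}r_m\leq\beta/\Delta .
\end{equation}
Let $e(x)$ and $g(x)$ be the resulting rates of eviction of $x$ and of supply to $x$. The \emph{saving} of a move is the old cost of its changed vertices, minus the new cost of its recoloured vertices, minus $\kappa_{\ph(t)}$ per unit supplied by each sold $t$. A set of arcs with early tails is \emph{$\zeta$-hollow} if no out-neighbourhood in it contains a clique larger than $\zeta\Delta$.

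\begin{lemma}\label{lem:round}
\begin{enumerate}[label=(\alph*)]
\item Let $D=\log^{10}\Delta$. Then $g(x)<e(x)+\beta/L$ for some $x$ that is a hole or has $e(x)>0$.
\item Let $B\subseteq V$, and suppose that every move changes a vertex of $B$, and recolours and supplies only vertices of $B$. Let $\mathcal H$ be $\zeta$-hollow with $\zeta\leq\beta/L$. Put $h(x)=1/2$ if $x\in B$ receives at least $\omega/2$ arcs of $\mathcal H$ from $B$, and $h(x)=1$ otherwise. Then
\[
\sum_m r_m\,\mathrm{saving}(m)\leq\sum_xh(x)\,(e(x)-g(x))_++O(\beta|B|/L).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), assume the contrary. In both parts, select each move $m$ independently with probability $r_m$. Two selected moves \emph{clash} if they change a common vertex or give one colour to $D$-linked vertices. We execute the selected moves that are in no clash.

Some vertices \emph{request} a colour. In (a), these are the holes and all vertices evicted by a selected move. In (b), such an evicted $x$ requests with probability $\min(1,(1-1/L)g(x)/e(x))$ if $g(x)\geq\beta/L$, and no other vertex requests. So a coloured $x$ requests with probability at most $(1-1/(2L))g(x)$.

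Suppose that a sale of $t$ in $m$ supplies $a$ to a vertex $x$ not changed by $m$, with $g(x)\geq\beta/L$. Toss a coin with success probability $Da/g(x)\leq2DL^2/(\beta\Delta)$. If it succeeds and $m$ is selected, $x$ gets an \emph{offer} of $\ph(t)$. The expected number of offers to $x$ is $(1-o(1/L))D$. A selected sale makes at most $(1-1/(3L))D$ offers to requesting vertices in expectation, or twice that if doubled. Here the holes contribute $o(1)$ by Lemma~\ref{lem:thin}.

The offer is \emph{spoilt} if $m$ is in a clash, or if a vertex linked to $x$ is given $\ph(t)$ by a selected move, or if such a vertex requests and has an offer of $\ph(t)$ from a guard other than $t$. By~\eqref{eq:rates}, a coloured vertex requests and is offered a given colour with probability at most $2\beta DL/\Delta$. A hole is offered it with probability at most $2DL^2/\Delta$, and $O(D^2\Delta/\log^{150}\Delta)$ holes are linked to $x$. So an offer has $O(D^{-6})$ causes of spoiling in expectation.

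Suppose that each requesting vertex has at least $(1-1/(8L))D$ unspoilt offers, and that each sale makes at most $(1-1/(4L))D$ offers to requesting vertices, or twice that if doubled. Spreading each request evenly gives a fractional matching. Hence there is an integral one, of no greater cost, that serves all requests and uses each sale once, or twice if doubled. Colouring the uncoloured requesting vertices accordingly gives a partial colouring.

\emph{(a)} A spoilt offer to $x$ is witnessed by at most five successful trials. Condition on the trials of at most $\log^2\Delta$ witnesses. The estimates above show that the expected number of further witnesses, for colours not involved in the fixed moves, is below $1/2$. Indeed, those that reuse a fixed move contribute $\log^{O(1)}\Delta/\Delta$. So, except with probability $2^{-\log^2\Delta}$, the spoilt offers to $x$ use $O(L\log^2\Delta)$ colours. With a similar probability, each guard of $x$ is sold by at most $\log^2\Delta$ selected moves, and then only $o(D/L)$ offers are spoilt. The numbers of offers are concentrated by Chernoff's bound, exposing first the moves and then the coins.

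For each pair $(P,c)$, the new vertices with $\ell_P\geq\Delta/D$ come from a single move or sale. By (L3), the others send at most $\tau\Delta/2$ edges to $P^+$, except with probability $\exp(-D/L^{O(1)})$. Here we use that each trial accounts for $O(L)$ newly coloured vertices. The dependency degree is $\Delta^{O(L)}$, so the local lemma gives a total admissible colouring, a contradiction.

\emph{(b)} Drop the sales with too many offers, then the requests with too few, and repair overloads by Lemma~\ref{lem:adm}(b). By the inequalities of Markov and Chebyshev, these losses and the clashes have expected cost $O(\beta|B|/L)$. Each $x$ is evicted without requesting with probability at most $(e(x)-g(x))_+$, plus $O(\beta/L)$ if $x\in B$. This would prove (b) with $h=1$, by minimality of the cost of $\ph$.

Now consider the new holes with $h(x)=1/2$. As long as two non-adjacent ones are still guarded by a common $t\in B$ along arcs of $\mathcal H$, give them $\ph(t)$ and evict $t$. Each such step saves $1$. Up to events of negligible probability, each neighbourhood has at most $2\beta\Delta$ vertices changed by selected moves. So each hole of this kind that remains has $\omega/3$ arcs of $\mathcal H$ that are either still valid or lost their tail in these steps. There are at most $\zeta\Delta|B|$ arcs of the first kind and $O(\beta^2L\Delta|B|)$ of the second in expectation. Thus $O(\beta|B|/L)$ such holes remain, which proves (b).
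\end{proof}

\subsection{The first price}

For a function $f$ and a set $A$, we write $f(A)=\sum_{x\in A}f(x)$. Given functions $p,q$ on $V$ and $z$ on $V\times[k]$, the \emph{net price} of a move is the $p$-weight of its evicted vertices, plus $z(v,c)$ for each $v$ recoloured $c$, minus the $q$-weight of its supply.

\begin{lemma}\label{lem:p}
Let $D=\log^{10}\Delta$. There are non-negative $p,q,z$ and $L'\to\infty$ with $q\leq p$, $q(V)=(1-o(1))p(V)>0$ and $\sum z=o(\Delta p(V))$, such that:
\begin{enumerate}[label=(\alph*)]
\item every move of size at most $L'$ has non-negative net price;
\item $\sum_y(p(y)-p'(y))_+=o(p(V))$, where $p'(y)$ is the least number with the following property. For any $\log\Delta$ colours other than $\ph(y)$, some move of size at most $L'$ avoiding them recolours $y$ at net price at most $p'(y)$, without selling $y$ or otherwise changing its class.
\end{enumerate}
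\end{lemma}
\begin{proof}
Let $V_1$ be the set of vertices with at least $\omega/2$ guards. It contains the holes, and all other vertices have $\omega/5$ free colours by~\eqref{eq:guards}. Consider the moves that evict only vertices of $V_1$. By Lemma~\ref{lem:round}(a), no rates satisfy~\eqref{eq:rates} and $g\geq e+\beta/L$ on $V_1$. Farkas' lemma gives $q_0\geq0$ supported on $V_1$, and multipliers $z_0(v),z_0(v,c)\geq0$ with $\sum z_0(v)+\sum z_0(v,c)/\Delta<q_0(V)/L$. For each move, the $q_0$-weight of its supply is at most that of its evicted set plus its multipliers.

Put $z(v,c)=z_0(v)+z_0(v,c)$ and $p_0(v)=q_0(v)+z_0(v)+(10/\omega)\sum_cz_0(v,c)$. An evicted vertex outside $V_1$ can instead take a free colour, so all moves of size at most $L_0=L$ have non-negative net price for $(p_0,q_0,z)$.

Let $L_{i+1}=L_i^{1/3}$ and $p_{i+1}=\min(p_i,p_i')$, where $p_i'$ is defined from $(p_i,q_0,z)$ with size bound $L_{i+1}$. Non-negativity passes to $p_{i+1}$ for size $L_{i+1}$, since evicted vertices can be recoloured by moves with disjoint sets of colours. Evicting and selling $t$ shows that $p_i(t)\geq q_0(K_t)/\Delta$. Hence $p_i(V)\geq\eps q_0(V)/2$. So we may choose $i$ with $L_{i+1}\to\infty$ and $p_i(V)-p_{i+1}(V)=o(p_i(V))$. Take $p=p_i$ and $q=\min(p,q_0)$.
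\end{proof}

\section{Prices force a piece}\label{sec:limit}

\subsection{Passing to the limit}

Suppose that Theorem~\ref{thm:main} fails. We take an ultraproduct of counterexamples with $\Delta\to\infty$, with the same $\gamma$, and use Loeb measures and their Fubini theorem; see~\cite{elek}. Every set below can be approximated by internal sets, to which finite counting applies. We identify bounded numbers with their standard parts.

Let $\mu$ be the probability measure on $V$ proportional to $p$. Locally, we measure sets of vertices and of colours by giving each element weight $1/\Delta$, and write $\sz{A}$ for this \emph{size}. Let $\rho$ be the limit of $\omega/\Delta$. A \emph{full clique} is a set of size $\rho$ that is a clique up to a null set. A vertex is \emph{almost complete} to a set if it misses only a null part of it.

A neighbour $u$ of $x$ is \emph{negligible} if $p(u)/p(x)$ is infinitesimal, and \emph{comparable} if this ratio and its inverse are bounded. For any set $Z$ we have $\sum_xp(N(x)\cap Z)\leq\Delta p(Z)$. So for almost every $x$, almost every neighbour is either negligible, or comparable and outside any given $\mu$-null set. Likewise, whether a set of connected configurations of comparable vertices is null does not depend on the vertex at which we root it. \emph{Apart from tokens, all vertices considered near $x$ are comparable to $x$.}

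Statements are understood to hold almost everywhere, and a \emph{generic} choice is a random choice from a non-null set. We also make non-generic choices, such as the ends of a non-edge in a set of size greater than $\rho$. These are always made after discarding the null sets of vertices and of vertex--colour pairs that violate earlier statements. The remaining ones are called \emph{good}.

We now define a second price. Weight an arc $t\to x$ by $p(x)/(\Delta p(V))$. As $\zeta$ decreases to $0$, the largest weight of a $\zeta$-hollow set has a limit. This limit is attained by a $\zeta$-hollow set $\mathcal H$ with $\zeta$ infinitesimal. Choose an unbounded $D\leq\log^{10}\Delta$ with $D^{-11}\geq\zeta$. Split $V$ into \emph{bands} in which $p$ varies by a factor of at most $\sqrt L$. With a suitable offset, almost no edge between comparable vertices joins two bands.

For each band $B$, apply linear programming duality to Lemma~\ref{lem:round}(b). We obtain $0\leq b\leq h$ and multipliers for~\eqref{eq:rates}, such that the saving of each move plus the $b$-weight of its supply is at most the $b$-weight of its evicted set plus its multipliers. Weighted as in Lemma~\ref{lem:p}, the multipliers sum to $O(|B|/L)$, so they are infinitesimal $\mu$-almost everywhere. Each vertex takes its value of $b$ from its own band. For $t\in B$, let
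\[
s(t)=\kappa_{\ph(t)}+\max_{A}\frac L\Delta\sum_{x\in A}\bigl(b(x)-\kappa_{\ph(t)}\bigr),
\]
over the sets $A\subseteq K_t\cap B$ with $|A|\leq\Delta/L$. We have three rules.

\begin{itemize}
\item[(R1)] Almost every vertex is coloured, and its guards have size at least $\rho+\exc(x)/(2\Delta)$.
\item[(R2)] For almost every arc $t\to x$, the vertex $t$ has a sale of $q$-weight at least $p(x)$, and
\[
p(x)\leq p(t),\qquad s(x)\leq b(x)\leq s(t)\leq b(t)\leq1 .
\]
\item[(R3)] Consider a bounded move on good pairs, with evicted set $E$. Its sales have $q$-weight at most $p(E)$. If all its vertices are comparable, then also
\[
\sum_{t\text{ sold}}s(t)\leq b(E)+\sum_c\kappa_cn_c,
\]
where $n_c$ is the growth of class $c$ when each sale counts as refilling its class once. A doubled sale counts twice, at the value given by its own set $A$.
\end{itemize}

Rule (R3) restates the two dual inequalities. A move violating one of them is \emph{profitable}. For (R2), the best sale of $t$ is at least as valuable as every vertex of $K_t$ outside its set $A$, and the arcs into these sets have null weight. The other inequalities come from evicting and selling a single vertex. For (R1), the holes are null by (R2) and Lemma~\ref{lem:thin}. The free colours are null by Lemma~\ref{lem:p}(b), so~\eqref{eq:guards} applies.

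A vertex is \emph{tight} if its guards have size $\rho$. A tight vertex $x$ has degree of size $1$ and $\ell(x)=o(\Delta)$. It has one or two tokens in almost every colour, and these make up almost all its neighbours. All moves below give each colour to at most two vertices that are not tight, so they cause no overload.

\subsection{Closed sets}

A set $U$ is \emph{closed} if it contains the guards of its vertices. Two vertices of the same colour cannot both be sold, and the next lemma circumvents this.

\begin{lemma}\label{lem:usable}
Let $U$ be a closed set of tight vertices, with $K_x\cap U$ non-null for $x\in U$. Let $Q\subseteq U$ be a set of good neighbours of a tight vertex, which is not a clique up to a null set. Then $Q$ has a non-null matching of non-edges $x\bar x$ of one of two kinds:
\begin{itemize}[noitemsep]
\item $x$ and $\bar x$ have different colours;
\item they have the same colour, and there is a non-null set of non-edges $uy$ with $u\in K_x\cap U$ and $y\in Q$ having no other tokens in that colour.
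\end{itemize}
\end{lemma}
\begin{proof}
After deleting a null set, each colour occurs at most twice in $Q$. If the first kind is not available, we get a non-null matching of monochromatic non-edges $x_i\bar x_i$. Let $\bar Q$ be the set of the $\bar x_i$. By tightness, a generic $y\in\bar Q$ has exactly the tokens $x_i,\bar x_i$ for generic $i$. So we are done unless, for generic $i$, a generic $u\in K_{x_i}\cap U$ is almost complete to $\bar Q$. Only $O(\Delta)$ vertices are almost complete to $\bar Q$. One of them then lies in $K_{x_i}$ for a non-null set of $i$, and misses all the corresponding $\bar x_i$, a contradiction.
\end{proof}

We call these non-edges \emph{usable}. To sell a usable non-edge of the second kind means to give its colour to a generic pair $u,y$ and to sell these. By restricting $\bar Q$, we can make the prices of $y$ arbitrarily close to those of $\bar x$.

A vertex $v$ is \emph{released at value $\sigma$} if, for any finite set of colours other than $\ph(v)$, some bounded move avoiding them evicts $v$ and satisfies $\sum s(t)-b(E\setminus\{v\})-\sum\kappa_cn_c\geq\sigma$. Then $b(v)\geq\sigma$, and we may go on to recolour $v$. Every $v$ is released at value $s(v)$.

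\begin{lemma}\label{lem:closed}
Let $U$ be closed, and suppose that $2s(x)>b(t)+\kappa_c$ for almost all $x,t\in U$ and $c$.
\begin{enumerate}[label=(\alph*)]
\item Each $t\in U$ is tight and $K_t\cap U$ is a full clique. The prices $p$ and $s=b$ are constant along the arcs in $U$.
\item Almost no arc $t\to v$ has $t\in U$ and $v\notin U$, with $v$ released at a value greater than $(b(t)+\kappa_{\ph(t)})/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first derive (b) from (a). Otherwise some $t$ guards a non-null set $O$ of such vertices, which we may take with distinct colours. Giving $\ph(t)$ to two non-adjacent ones is profitable. So $O$ is a clique, and some $v\in O$ has a good non-neighbour $x$ in $K=K_t\cap U$. Give $\ph(t)$ to $v$ and $x$. If their colours differ, this is profitable. So we may assume that $x$ is the only non-neighbour of $v$ in $K$ and has its colour. That colour is now free on $K$ and on $K_x\cap U$. These are disjoint full cliques, so we can give it to a usable non-edge, which is again profitable.

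We turn to (a). There is no bounded fork in $U$, since executing it and selling its last pair is profitable. No set $K_t\cap U$ has a non-null monochromatic subset, since a doubled sale would be profitable. A set $Z$ as in Lemma~\ref{lem:fork} is either monochromatic, or contains an edge and has at most $2\Delta$ vertices. So, after discarding a null set of paths, each $t$ starts at most $2\Delta\omega^{j-1}$ paths of length $j$ in $U$.

Start at $x_0\in U$ according to $\mu$, and let $x_{i+1}$ be a random guard of $x_i$. Let $d(x)\geq\rho$ be the size of the set of guards of $x$. As $p$ does not decrease along this walk, the path count gives, for every set $A$,
\[
\int\mathbf 1_A(x_j)\prod_{i<j}\frac{d(x_i)}\rho\ \leq\ \frac2\rho\,\mu(A).
\]
So the laws of the $x_j$ have bounded densities, and $\sum_i\int\log(d(x_i)/\rho)$ is finite. A weak limit of their averages is therefore a stationary measure with bounded density, carried by tight vertices. Its support $U_0$ is closed, and $K_t\cap U_0$ is non-null for $t\in U_0$.

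By Lemma~\ref{lem:usable} and (R3), each $K_t\cap U_0$ is a clique, so has size at most $\rho$. Comparing the sums of $p(x)$ and of $p(t)$ over the arcs $t\to x$ in $U_0$ shows that these cliques are full and that $p$ is constant along arcs. The walk thus preserves $\mu$ on $U_0$, so the inequalities between $s$ and $b$ in (R2) are equalities. Hence (a) and (b) hold for $U_0$. By (b), the set $U\setminus U_0$ is closed. The walk cannot leave it, so it is null.
\end{proof}

\subsection{Exchanges}

In this subsection and the next, $T=\{s=1\}$. We only use (R1)--(R3), and \emph{the same proofs apply to $T=\{s>1/2\}$ if the late colours form a null set}. In both cases $T$ is closed and Lemma~\ref{lem:closed} applies. We write $C_t=K_t\cap T$ and $d_T(x)=\sz{N(x)\cap T}$. By (R2) and Lemma~\ref{lem:closed}(b),
\begin{equation}\label{eq:release}
\text{a vertex released at value $1$ (respectively, at a value above $1/2$) lies in $T$.}
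\end{equation}

An \emph{exchange} gives a colour $c$ to an independent set $I\subseteq T$ and sells $I$. It evicts the tokens of $I$, which must form a set $E\subseteq T$ with the same cardinality and the same total prices as $I$. A \emph{slide} is an exchange with $E=\{u\}$ and $I=\{x\}\subseteq C_u$. A weighted family of bounded exchanges is \emph{spread} if, for each $c$:
\begin{itemize}[noitemsep]
\item those evicting a given vertex have weight $O(1)$, and those among them that involve a given further colour have weight $O(1/\Delta)$;
\item those with a given vertex in $I$ have weight $O(1/\Delta)$.
\end{itemize}
The slides, with weight $1/\Delta$ each, are spread. We also allow countable unions of spread families.

For a vertex $v\notin E$ of colour $c$, let $G_v$ be the set of vertices of $T$ that become guarded by $v$ after the exchange. Let $L_v=C_v\cap N(I)$ be the set of those that cease to be. No $y\in T$ loses all its tokens, by (R3). If $y\in G_v$, then giving $c$ to $y$ shows that $p(v)\geq p(y)$, and in a spread family it releases $v$ at value $s(y)$. So $v\in T$ by~\eqref{eq:release}.

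\begin{lemma}\label{lem:gain}
Almost every exchange of a spread family satisfies $\sum_v(|G_v|-|L_v|)_+=o(\Delta)$. For slides evicting $u$, this remains true if $L_v$ is restricted to vertices with a non-null set of neighbours in $C_u$.
\end{lemma}
\begin{proof}
Fix a good $v$ and a small $\xi>0$. It suffices to show that the weighted sum of $(|G_v|-|L_v|)_+$ over the exchanges is $O(\xi\Delta)$. An exchange gaining $y$ evicts its other token. So $y$ is gained with weight $O(1)$, and the exchanges with $G_v\neq\emptyset$ have weight $O(\Delta)$. We consider only these.

Delete from $G_v$ the vertices whose colour is involved in the exchange. By (R3), the non-neighbours in $C_v$ of a remaining $y$ lie in $L_v$, except for $O(1)$ whose colour is involved or equals $\ph(y)$. If $|L_v|\leq\xi\Delta$, also delete each $y$ that has a non-neighbour in $C_v$ of an involved colour. Such a $y$ has $O(\xi\Delta)$ non-neighbours in $C_v$, so it is deleted with weight $O(\xi)$. Call the resulting set $G'$. Let $L'$ consist of the vertices of $C_v$ that have a non-neighbour in $G'$, and lie in $L_v$ or have an involved colour. Then $L'\subseteq L_v$, apart from $O(1)$ vertices in exchanges of total weight $O(1/\xi)$.

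Suppose that the weighted sum of $(|G'|-|L'|)_+$ is $a\Delta$ with $a>0$. Select each exchange with $|G'|>|L'|$ with probability $\theta$ times its weight, for a small constant $\theta$. Let $Q$ be obtained from $C_v$ by removing all selected sets $L'$ and adding all selected sets $G'$. Then remove an added vertex $y$ if another selected exchange involves $\ph(y)$, gives $c$ to a neighbour of $y$, or conflicts with the exchange gaining $y$. A conflict means a common vertex, a common colour other than $c$, or an edge between the two sets $I$. Each added $y$ is removed with probability $O(\theta)$, so some outcome has $\sz Q\geq\rho+a\theta-O(\theta^2)>\rho$. Thus $Q$ has a usable non-edge. After at most two compatible exchanges, which avoid its colours, both ends are guarded by $v$. Giving them $c$ is profitable, a contradiction.

For slides, also delete the vertices $y$ gained with weight less than $\xi$. A non-neighbour in $C_v$ of a remaining $y$, if its colour is not $\ph(y)$, is adjacent to all but $O(1)$ of the $x\in C_u$ whose slide gains $y$. There are $O(1)$ other non-neighbours, and those with fewer than $\xi\Delta$ neighbours in $C_u$ contribute $O(\xi)$ for each $y$.
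\end{proof}

The \emph{waste} of an exchange is the size of the set of vertices of $T$ that have at least three tokens afterwards. For $x\in I$, let $C'_x$ be the subset of $T$ guarded by $x$ afterwards. It is a clique by Lemma~\ref{lem:usable} and (R3).

\begin{lemma}\label{lem:waste}
Almost every exchange of a spread family satisfies
\[
d_T(I)-d_T(E)\ \geq\ \mathrm{waste}+\sum_{x\in I}(\rho-\sz{C'_x}).
\]
\end{lemma}
\begin{proof}
The left side is the total change in the numbers of tokens of the vertices of $T$. For $N\geq1$ we have $N=2-\mathbf 1_{N=1}+(N-2)_+$. By Lemma~\ref{lem:gain}, the size of the set with one token changes by at most $\sum_{x\in I}\sz{C'_x}-\rho|E|$.
\end{proof}

\subsection{Blocks}

\begin{lemma}\label{lem:blocks}
Up to null sets, $T$ splits into \emph{blocks}, such that the neighbours in $T$ of a vertex lie in its block. The prices are constant on each block $X$, and one of the following holds.
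\begin{itemize}[noitemsep]
\item $X$ is a full clique. We put $\alpha(X)=1$.
\item $\sz X>2\rho$, and the non-neighbours in $X$ of each of its vertices form a full clique. We put $\alpha(X)=2$.
\end{itemize}
In almost every colour, either the vertices of $X$ have no token in $T$, or their only tokens are $\alpha(X)$ vertices of $X$.
\end{lemma}
\begin{proof}
We work in a generic colour. A vertex of $T$ is \emph{private} if it has one token.

\medskip\noindent\textbf{Step 1: slides.}
Each vertex of $T$ has in- and out-neighbourhoods of size $\rho$. So for $y\in T$, over all colours, the slides that bring a token into $N(y)$ have the same weight as those that take one out. The latter put $y$ in some $G_v$, with $p(v)\geq p(y)$. The former put $y$ in some $L_v$, with $p(v)=p(y)$, or give it a third token. Integrating over $y$ and comparing with Lemma~\ref{lem:gain}, we find equality throughout. Hence:
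\begin{itemize}[noitemsep]
\item[(S1)] the private neighbours of a vertex with two tokens lie in the cliques of these tokens;
\item[(S2)] for a generic edge $xz$ with $x\in C_u$, $z\in C_v$ and $u\neq v$, the set $N(z)\cap C_u$ is non-null, and by symmetry so is $N(x)\cap C_v$;
\item[(S3)] slides satisfy $\sum_v\bigl||G_v|-|L_v|\bigr|=o(\Delta)$, so $d_T$ is constant along arcs.
\end{itemize}
Thus a generic neighbour in $T$ of $x\in C_t$ is adjacent to $t$ or to a non-null part of $C_t$. This implies:
\begin{itemize}
\item[(S4)] if $W\subseteq T$ has finite size and each vertex of a non-null set $A\subseteq T$ has a non-null set of neighbours in $W$, then $A\cap C_t$ is non-null for some $t$.
\end{itemize}
Indeed, for some $\xi>0$, there are $\Omega(\Delta^2)$ arcs into $A$ whose tail $t$ has $\xi\Delta$ neighbours in $W$ or $\xi\Delta^2$ edges between $C_t$ and $W$. Only $O(\Delta)$ such tails exist.

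\medskip\noindent\textbf{Step 2: prices and degrees are constant along edges.}
Let $e\in T$ have two tokens $u,w$, with $u\in T$. If $e$ is not almost complete to $C_u$, let $x(e)\in C_u$ be a generic non-neighbour. Any non-null set of the other such neighbours $e$ of $u$ contains a non-null clique, by (S4). Together with $C_u$, it therefore spans a non-null matching of usable non-edges. By exhaustion, almost every $e$ gets a partner $x(e)\in C_u$. We consider the move giving the colour to $e$ and $x(e)$, with total weight $1/\Delta$ for each $e$. By (R3), $p(w)\geq p(e)$.

We check that this family satisfies the conditions for being spread. The only doubt is that, for a non-null set $A$ of neighbours $e$ of $w$, the matched partners $x(e)$ might all have one colour. We may then assume that the tokens $u=u(e)$ are distinct, and that each $e$ is almost complete to $C_{u(e)}$.

Suppose that $A$ has a non-null set of non-edges $ef$. For a generic one, $\{e,f,x(e),x(f)\}$ is independent by (S1). Only boundedly many of the disjoint cliques $C_{x(f)}$ are almost complete to $C_{x(e)}$. So $x(e)$ and $x(f)$ can be replaced in their class by non-adjacent generic vertices, which are then sold. This move evicts only $u(e),u(f),w$, and it is profitable. Otherwise, (S4) gives $t$ with $A\cap C_t$ non-null. For a non-null set of $e\in A\cap C_t$, half of $C_{u(e)}$ then lies in one set of finite size, by the remark before (S4). This is impossible, as these cliques are disjoint.

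So $w$ is released at value $s(e)$, up to an arbitrarily small error, and $w\in T$ by~\eqref{eq:release}. Exchanging the roles of $u$ and $w$, we obtain $p(u)\geq p(e)$ and $s(u)\geq s(e)$ for almost every ordered edge $ue$ of $T$. By symmetry these are equalities, so our moves are exchanges. Lemma~\ref{lem:waste} and (S3) now give $d_T(e)\geq d_T(w)$, and symmetry again gives equality. By Lemma~\ref{lem:waste}:
\begin{itemize}
\item[(S5)] in a spread family of connected exchanges, there is no waste and every $C'_x$ is a full clique.
\end{itemize}
The families in Steps 3 and 4 are spread. Indeed, by (S2) their tokens are joined by non-null sets of edges between their cliques, and their other vertices are generic or come from a non-null matching in the neighbourhood of a token.

\medskip\noindent\textbf{Step 3: a private vertex sees at most one other clique.}
Let $y\,x\,z$ be a generic path with $x\in C_u$, $y\in C_v$, $z\in C_w$ and $u,v,w$ distinct. Then $yz$ is an edge, as otherwise the exchange $\{y,z\}$ has waste in $C_u$. Suppose that such paths exist. By the transitivity just proved, $y$ and $z$ have the same neighbours $A_u$ in $C_u$. Define $A_v$ and $A_w$ similarly. We may assume that $A_u$ is the smallest of these three non-null sets. Let $Z=C_u\setminus A_u$. If $Z$ is null, a usable non-edge of $C_v\cup C_w$ gives an exchange with waste in $C_u$. So $Z$ is non-null. By transitivity again, it has no neighbours in $A_v\cup A_w$.

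Let $B_v$ and $B_w$ be the sets gained by $v$ and $w$ in the slide to $x$. They are cliques, with the sizes of $A_v$ and $A_w$ by (S3). For generic $x'\in Z$, the set $B_v\setminus N(x')$ is gained in both slides. It is thus complete to $C_v\setminus N(x)$ and to $C_v\setminus N(x')$, which cover $C_v$, so it is null. Hence $Z$ is almost complete to $B_v$, and likewise to $B_w$.

The set $Z\cup B_v\cup B_w$ has size greater than $\rho$, so it has a non-null matching of usable non-edges. A non-edge $ef$ between $B_v$ and $B_w$ gives the exchange $\{x,e,f\}$, with waste in $Z$. So $B_v\cup B_w$ is a clique. But a non-edge $x'e$ between $Z$ and, say, $B_v$ then gives the exchange $\{x',e\}$, with waste in $B_w$. This contradicts (S5).

\medskip\noindent\textbf{Step 4: each token has at most one partner.}
Call $v$ a \emph{partner} of $u$ if a non-null set of edges joins $C_u$ and $C_v$. By Step 3 and (S3), if $x\in C_u$ sees $C_v$, then the vertices of $T$ in $N(u)\setminus N(x)$ form a non-null set with tokens $u,v$. If $x$ sees no other clique, this set is null. Suppose that $u$ has two partners $v,w$. Take generic $x\in C_u$ seeing $C_v$, generic $e\in T\cap N(u)\setminus N(x)$, and generic $z\in C_w$ seeing $C_u$. The set $\{x,e,z\}$ is independent by (S1) and Step 3. This exchange has waste in $N(z)\cap C_u$, a contradiction.

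\medskip\noindent\textbf{Step 5: the blocks.}
If $d_T(u)=\rho$, then $C_u$ is a block. Otherwise, take a generic $e\in T$ with tokens $u,w$, where $w$ is the partner of $u$ if there is one. Assume first that $u$ and $w$ have no partner outside $\{u,w\}$. Let $X$ be the set of vertices of $T$ with no token outside $\{u,w\}$.

Consider the two exchanges of Step 2 that pair $e$ with a vertex of $C_u$ and with a vertex of $C_w$. By Step 4, these vertices are almost complete to $T\cap N(u)\setminus X$ and to $T\cap N(w)\setminus X$ respectively. As there is no waste, (S1) shows that all neighbours of $e$ in $T$ lie in $X$. By (S5), $X\setminus N(e)$ is a full clique. Hence $d_T(u)=d_T(w)=d_T(e)=\sz X-\rho$, so $u$ and $w$ have no neighbours in $T\setminus X$ either. By (S3) and (S5), the vertices of $C_u\cup C_w$ have the same two properties as $e$. Thus $X$ is a block with $\alpha(X)=2$.

In particular, a token with a partner shares no generic vertex of $T$ with a third token, so our assumption always holds. Blocks are connected, so they do not depend on the colour.
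\end{proof}

\subsection{Vertices outside the blocks}

Here $T=\{s=1\}$. Any finite set of good vertices of $T$ can now be sold together, provided that their colours are not otherwise used. Indeed, we replace the vertices of one colour in one block by a generic guarded vertex or a generic non-edge, and sell those. Also, if $y\notin T$ has a non-null set of neighbours in a block, then the block has no token of colour $\ph(y)$. Each of these neighbours has exactly one token of that colour besides $y$, which we call its \emph{mate}.

\begin{lemma}\label{lem:half}
If $y\notin T$ has a set of guards in $T$ of size at least $3\rho/4$, then $b(y)\leq1/2$.
\end{lemma}
\begin{proof}
We show that, for $t\in T$ of early colour, all cliques of $K_t\setminus T$ are null. By the choice of $\mathcal H$, almost all arcs from such $t$ to $V\setminus T$ then belong to $\mathcal H$, and $b(y)\leq h(y)=1/2$.

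Otherwise there is a non-null matching of non-edges $yx$ between $K_t\setminus T$ and $C_t$. Choose $t,y,x$ generically in this family. Every vertex of $K_t\setminus T$ is almost complete to $C_t$: otherwise it takes $\ph(t)$ together with a generic non-neighbour at net price zero, contrary to Lemma~\ref{lem:p}(b). Take a generic $x'\in C_t$, with mate $o\notin T$ in the colour of $y$. Let $M$ be the move that gives $\ph(t)$ to $y$ and $x$, gives $\ph(y)$ to $x'$, sells $x,x'$ and evicts $t,o$. By (R3), $o$ is comparable and $b(o)=1$. So a generic guard $t'$ of $o$ lies in $T$.

If $o$ has a good non-neighbour other than $x$ in $C_{t'}$, we extend $M$ by giving $\ph(t')$ to both, which is profitable. Suppose that $x$ is its only good non-neighbour in $C_{t'}$ for almost every $t'$. Then $x$ is determined by $o$. As $x$ is tight, they have the same guards, so $t$ guards $o$. Giving $\ph(t)$ to $o$ as well is profitable.

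Hence, for some $t'$, a non-null set $O$ of such vertices $o$ is complete to the good part of $C_{t'}$. All cliques of $O$ are null. Choose the move $M$ at random for each $o\in O$. After shrinking $O$, each vertex serves as $x$ with total probability $O(1)$, the colours of $t$ and $x'$ take each value with probability $O(1/\Delta)$, and $\ph(t')$ is not involved. Equal colours among sold vertices are harmless. So only $O(\Delta)$ pairs of the chosen moves are incompatible in expectation, and a non-null subset of $O$ has compatible moves. It contains a non-edge. Executing both moves and giving $\ph(t')$ to its ends is profitable.
\end{proof}

The late colours serve only for the next lemma. Let $c_0=\eps/100$.

\begin{lemma}\label{lem:hard}
Each $y\notin T$ has a set of size at least $\rho/4$ of neighbours $x\in T$ such that both $x$ and its mate in the colour of $y$ have $p$-price at least $c_0\rho\,p(y)$.
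\end{lemma}
\begin{proof}
For $0<\gamma'\leq\gamma$, call the last $\gamma'\Delta$ colours the \emph{window}. Let $\theta=\gamma'+\mu(1-\gamma'\leq s<1)$, which tends to $0$ with $\gamma'$. A vertex $u\notin T$ with a window colour has $s(u)\geq1-\gamma'$. By (R2) and Lemma~\ref{lem:closed}(b), its early guards satisfy $1-\gamma'\leq s<1$. By minimality of the cost, the window-coloured vertices guarded by an early vertex form a clique, so there are at most $\gamma'\Delta$ of them. Hence these vertices $u$ have measure $O(\gamma'\theta)$.

So, for all but a proportion $O(\sqrt\theta)$ of the pairs $(y,c)$ with $c$ in the window, $y$ has boundedly many tokens and those outside $T$ have total price at most $\sqrt\theta\,p(y)$. Such a pair is \emph{clean} if $c$ is also allowed at $y$. Recall that a proportion $\tau$ of the window is allowed at each vertex.

For a set $A$ of one or two vertices outside $T$ and a block $X$, let $\alpha'$ be $0$, $1$ or $2$ according as $\sz{X\setminus N(A)}$ is zero, in $(0,\rho]$, or greater than $\rho$. The \emph{loss} of $A$ at $X$ is $\alpha(X)-\alpha'$. A loss of $1$ forces $\sz{X\cap N(A)}\geq\rho$, and a loss of $2$ forces $\sz{X\cap N(A)}>2\rho$. If $A$ is independent and $c$ is clean for its members, we can give $c$ to $A$ as follows. In each block with a token adjacent to $A$, replace the tokens by $\alpha'$ vertices of $X\setminus N(A)$, generic or forming a usable non-edge, and sell these. Evict the other tokens of $A$. The net price is at most $\sqrt\theta\,p(A)$ plus the sum of the losses weighted by the prices of the blocks.

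Let $W(y)$ be the largest price of a block at which $y$ has a loss. Letting $\gamma'$ tend to $0$, Lemma~\ref{lem:p}(b) gives $p(y)\leq W(y)/\rho$. Call a neighbour $x\in T$ of $y$ \emph{costly} if $x$ and its mate both have price at least $c_0W(y)$. Suppose that the costly neighbours have size less than $\rho/4$ for a non-null set of $y$.

Take $\gamma'$ small. By averaging, we find a block $X$ of price $W$, a window colour $c$ with tokens in $X$, and a non-null set $Y_0$ of such vertices $y$ with the following properties. They have distinct colours, $c$ is clean for them, $W(y)=W$, and they have the same loss $\lambda\geq1$ at $X$. Here we used that, by (R3), a clean pair $(x,c)$ with $x\in T$ has a token in $T$. After shrinking $Y_0$, there is a good set $J\subseteq X$ of $\alpha(X)-\lambda\leq1$ vertices with no neighbour in $Y_0$. Let $K\subseteq X$ be a full clique with no neighbour in $J$.

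The set $K\cup Y_0$ has a non-edge. If it is $yy'$ within $Y_0$, let $A=\{y,y'\}$ and replace the tokens of $X$ by $J$, losing $\lambda$. If it is $yx$ with $x\in K$, let $A=\{y\}$ and replace them by $J\cup\{x\}$, losing $\lambda-1$. Treat the other blocks as above.

Now give the old colours of $A$ to neighbours that are not costly, sell these, and evict their mates. In $X$ we can do this for $\lambda$ vertices per member of $A$, which exceeds the loss by at least one. In any other block of price at least $c_0W$, we can match the loss. Indeed, the costly neighbours of $A$ have total size less than $\rho/2$. For a loss of $2$, either each of two members of $A$ has a non-null set of other neighbours in the block, or one member has such a set of size greater than $\rho$. There are at most $2/\rho$ units of loss in all. So the net price is at most
\[
-W+(2/\rho+4)c_0W+2\sqrt\theta\,W/\rho<0,
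\]
contrary to (R3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}
So far $\gamma>0$ was arbitrary. Each of our almost-everywhere statements says that certain internal sets have arbitrarily small measure, and the constants in Lemmas~\ref{lem:half} and~\ref{lem:hard} do not depend on $\gamma$. By a diagonal choice of finite graphs, we obtain a new ultraproduct in which $\gamma$ is infinitesimal, (R1)--(R3) hold, and there is an internal set $T$ with the following properties.
\begin{itemize}
\item[(T1)] $T$ is closed and $s=1$ on $T$.
\item[(T2)] If a vertex of $T$ has one token in $T$, then all its tokens of that colour are in $T$. If two generic non-adjacent vertices of $T$ have together only two tokens in a colour, both comparable to them, then these are in $T$.
\item[(T3)] The conclusions of Lemmas~\ref{lem:half} and~\ref{lem:hard} hold.
\end{itemize}
The two parts of (T2) come from Lemma~\ref{lem:blocks} and from~\eqref{eq:release}. Almost every colour now has cost $0$. Let $Y=V\setminus T$. By (T3), $T$ is not null.

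\medskip\noindent\textbf{Step 1: $b=1/2$ on $Y$.}
Lemma~\ref{lem:blocks} applies to $T^*=\{s>1/2\}$, which contains $T$. As $T$ is closed and the walk along guards preserves $\mu$ on $T^*$, no arcs join $T$ and $T^*\setminus T$. Suppose that a block $X$ of $T^*$ is not contained in $T$. By (T3), $A=X\cap T$ is non-null, so $\alpha(X)=2$. In the colour of a generic vertex of $X\setminus T$, (T2) shows that almost all pairs in $A$ are adjacent. Take a generic $u\in A$, and let $w$ be the other token of $X$ in its colour. The clique guarded by $w$ misses $u$, so it lies outside $A$, and $w\notin T$. By (T3), $w$ has a non-null set of neighbours in $A$. These have both tokens $u$ and $w$, contrary to (T2).

So $T=T^*$. If $y\in Y$ had $b(y)>1/2$, all its guards would be in $T$, contrary to (T3). Hence $b\leq1/2$ on $Y$.

Call a neighbour $x\in T$ of $y\in Y$ \emph{hard} if its mate in the colour of $y$ is comparable, and \emph{soft} if it is negligible. The hard neighbours of $y$ form a non-null set by (T3). Giving $\ph(y)$ to one of them releases $y$ at value $1/2$, so $b=1/2$ on $Y$. They form a clique, since giving $\ph(y)$ to a usable non-edge among them earns $2$ and costs at most $3/2$. We denote their block by $X(y)$.

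\medskip\noindent\textbf{Step 2: guards in $T$.}
Consider a generic arc $t\to y$ with $t\in T$ and $y\in Y$. Then $y$ is complete to the good part of $C_t$, as otherwise we earn $3/2$ by evicting $t$. So every non-null subset of $K_t\cap Y$ has a non-edge with distinct colours.

Let $X$ be the block of $t$. The soft neighbours of $y$ in $X$ are null. Otherwise, give $\ph(t)$ to two non-adjacent such vertices of $K_t\cap Y$, and give their colours to soft neighbours. This earns $2p(t)$ and costs $p(t)$. Hence $X=X(y)$ and $N(y)\cap X=C_t$. If $\alpha(X)=2$, then $X\setminus N(y)$ has a usable non-edge. Giving $\ph(t)$ to it and to $y$ earns $5/2$ and costs $2$. So $X(y)$ is a full clique, all of whose vertices are hard neighbours of $y$.

\medskip\noindent\textbf{Step 3: there are no guards in $Y$.}
Let $\Phi$ be the set of $u\in Y$ for which $K_u\cap Y$ is non-null. This set $K_u\cap Y$ is complete to the good hard neighbours of $u$. Otherwise, giving $\ph(u)$ to a non-edge between the two sets earns $3/2$ and costs $1$.

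Suppose that $u\in\Phi$ has a non-null set of guards in $T$. Its hard neighbours form a full clique by Step 2, so $K_u\cap Y$ has a non-edge with distinct colours. Giving it $\ph(u)$ earns $1$ and costs $1/2$, which is impossible. So the guards of $\Phi$ lie in $Y$, and $\Phi$ is closed. On $\Phi$ we have $s=b=1/2$, so Lemma~\ref{lem:closed} shows that $K_u\cap\Phi$ is a full clique. With the hard neighbours of $u$, it forms a clique of size greater than $\rho$. Thus $\Phi$ is null. By (R1) and Step 2, each $y\in Y$ is tight and is guarded by almost every vertex of $X(y)$.

\medskip\noindent\textbf{Step 4: finding a piece.}
Let $y\in Y$, take generic $x,t\in X(y)$, and let $o$ be the mate of $x$ in the colour of $y$. Then $X(o)=X(y)$. Giving $\ph(t)$ to $y$ and $o$, and $\ph(y)$ to $x$, has net price zero. If $y$ had a generic soft neighbour, it would lie in another block, and giving it $\ph(y)$ too would be profitable. So all neighbours of $y$ in $T$ lie in $X(y)$.

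Let $X$ be a generic block, and consider a colour with no token in $X$. By (R3), each $x\in X$ has a comparable token of this colour. This token lies in $Y$, so $x$ is hard for it. Thus $\alpha(X)=1$, and both tokens of $x$ lie in $Y_X=\{y\in Y:X(y)=X\}$.

If $\alpha(X)=2$, there is therefore no such colour. The vertices of $X$ are tight, so they have degree $1$ in $X$, and $\sz X=1+\rho$. After removing a set of arbitrarily small size, $X$ is a piece of type (II).

If $\alpha(X)=1$, then $\sz{Y_X}=1-\rho$ and $Y_X$ is complete to $X$, up to null sets. Suppose that a generic $y\in Y_X$ has a non-null set of non-neighbours in $Y_X$. By Step 2, this set has a non-edge, so we get an independent triple with distinct colours, guarded by a generic $t\in X$. Giving it $\ph(t)$ earns $3/2$ and costs $1$, which is impossible. So the vertices of $X\cup Y_X$ have degree $1$ in this set. After removing a set of arbitrarily small size, it is a piece of type (I).

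In both cases, $V$ contains a piece in some of our finite graphs. This contradicts the maximality of the family of pieces.
\end{proof}

\end{document}
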